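\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \CC {\mathbb C}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \cG {\mathcal G}
\def \eps {\varepsilon}
\def \id {{\rm Id}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A sharp Cram\'er theorem for the marginals\\ of log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how far into the tails the central limit theorem for convex sets is valid.
For any isotropic, log-concave measure in $\RR^n$, the density of the marginal in a typical
direction equals the Gaussian density times $\exp(O((1+t^4)/n))$ at all points
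$|t|\leq c\sqrt{n/\log n}$. Neither the error term nor the range can be improved.
We also construct a direction in which the factor is $\exp(O(1+t^4/n))$ throughout the range
$|t|\leq c\sqrt n$, as it is for the Euclidean ball.
\end{abstract}

\section{Introduction}

For sums of independent random variables, the Berry-Esseen bound on the absolute error of the
Gaussian approximation is complemented by Cram\'er's theorem, which bounds the relative error
far into the tails. We prove a theorem of the second kind for log-concave distributions,
assuming neither independence nor symmetry.
A random vector $X$ in $\RR^n$ is \emph{log-concave} if its density is $e^{-V}$ for a convex
$V:\RR^n\to\RR\cup\{+\infty\}$. It is \emph{isotropic} if it has mean zero and identity
covariance. For $\theta\in S^{n-1}$ let $p_\theta$ be the log-concave density of
$\langle X,\theta\rangle$. Let $\sigma_{n-1}$ be the uniform probability measure on $S^{n-1}$,
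and let $Z$ be a standard Gaussian random variable, with density $\varphi$.

\begin{theorem}\label{thm_main}
For any isotropic, log-concave random vector $X$ in $\RR^n$, $n\geq2$, there is a set
$\Theta\subseteq S^{n-1}$ with $\sigma_{n-1}(\Theta)\geq 9/10$ such that every
$\theta\in\Theta$ satisfies
\begin{equation}\label{eq_main}
 \left|\log\frac{p_\theta(t)}{\varphi(t)}\right|\leq C\,\frac{1+t^4}{n}
 \qquad\text{for all } |t|\leq c\sqrt{\frac{n}{\log n}}.
\end{equation}
Here $c,C>0$ are universal constants.
\end{theorem}

If we are free to select the direction, then the logarithm disappears from the range.

\begin{theorem}\label{thm_exist}
Under the same assumptions, there is $\theta\in S^{n-1}$ with
\begin{equation}\label{eq_exist}
 \left|\log\frac{p_\theta(t)}{\varphi(t)}\right|\leq C\left(1+\frac{t^4}{n}\right)
 \qquad\text{for all } |t|\leq c\sqrt n.
\end{equation}
Moreover, the left-hand side tends to zero as $(1+t^4)/n\to0$, uniformly in $X$.
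\end{theorem}

By integration we obtain asymptotics for tails and for moments.

\begin{corollary}\label{cor_main}
For $\theta\in\Theta$, $0\leq t\leq c\sqrt{n/\log n}$ and $1\leq p\leq cn/\log n$,
$$
 \left|\log\frac{\PP(\langle X,\theta\rangle\geq t)}{\PP(Z\geq t)}\right|\leq C\,\frac{1+t^4}{n}
 \qquad\text{and}\qquad
 \left|\frac{\|\langle X,\theta\rangle\|_p}{\|Z\|_p}-1\right|\leq \frac{Cp}{n}.
$$
The direction in Theorem \ref{thm_exist} satisfies
$\|\langle X,\theta\rangle\|_p=(1+o(1))\|Z\|_p$ whenever $1\leq p=o(n)$.
\end{corollary}

The error term in (\ref{eq_main}) and the ranges in both theorems are optimal. If $X$ is uniform
in a Euclidean ball, then in every direction
$$
 \log\frac{p_\theta(t)}{\varphi(t)}=-\frac{t^4-6t^2+3}{4n}+O\left(\frac{1+t^6}{n^2}\right)
 \qquad(|t|\leq\sqrt n/2),
$$
and $p_\theta$ vanishes for $|t|>\sqrt{n+2}$. Suppose next that the coordinates of $X$ are
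independent, symmetric exponential variables. Then
$\PP(\langle X,\theta\rangle\geq t)\geq\frac14\exp(-\sqrt2\,t/\max_i|\theta_i|)$, and
$\max_i|\theta_i|\geq\sqrt{(\log n)/n}$ outside a set of measure $o(1)$. At
$t=6\sqrt{n/\log n}$ the tail of a typical marginal is therefore at least $e^{-t^2/4}/4$.
We do not know whether the direction in Theorem \ref{thm_exist} can be chosen so that the
error is also $O(1/n)$ for bounded $t$.

\medskip
The central limit problem for convex bodies, see Anttila, Ball and Perissinaki \cite{ABP}, was
solved by Klartag \cite{Kclt}. The ratio $p_\theta/\varphi$ was studied by Sodin \cite{Sodin},
Klartag \cite{Kpower}, and Eldan and Klartag \cite{EK}. The last two papers show that it is
$1+O(n^{-\kappa})$ for $|t|\leq cn^{\kappa}$, where $\kappa>0$ is a small constant, outside a
very small set of directions. Theorem \ref{thm_main} identifies $|t|=o(n^{1/4})$ as the precise
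zone in which the ratio tends to one. As for the absolute error, the optimal rate $1/n$ was
found recently by Hu \cite{Hu} for the Wasserstein distance and by Klartag \cite{Krev} for the
Kolmogorov distance, following Bobkov, Chistyakov and G\"otze \cite{BCG}. For typical
directions, both rates follow by integrating (\ref{eq_main}).

At the other end of the range lies V.~Milman's question on subgaussian directions.
Letwin and Mikulincer \cite{LM} proved that an isotropic convex body has directions with
$c\sqrt p\leq\|\langle X,\theta\rangle\|_p\leq C\sqrt p$ for $1\leq p\leq n$.
Theorem \ref{thm_exist} gives an almost-isometric form of this statement.
See Bizeul \cite{Bizeul} and Paouris and Pathak \cite{PP} for related sharp bounds on the mean width.

\medskip
Most of our work concerns the logarithmic Laplace transform
$\Lambda(z)=\log\EE e^{\langle X,z\rangle}$.

\begin{theorem}\label{thm_laplace}
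Let $X$ be as above, with $n\geq C$, and consider the inequality
\begin{equation}\label{eq_laplace}
 \left|\Lambda(t\theta)-\frac{t^2}{2}\right|\leq C\left(\frac{t^4}{n}+n^{-1/5}\right).
\end{equation}
\begin{enumerate}
\item[(i)] For a set of directions $\theta$ of measure at least $0.98$, it holds for all
$|t|\leq c\sqrt{n/\log n}$.
\item[(ii)] For at least one direction $\theta$, it holds for all $|t|\leq c\sqrt n$.
\end{enumerate}
\end{theorem}

The difficulty is that we have no control of the covariance of the law of $X$ after tilting by
$e^{\langle z,x\rangle}$, for a long random vector $z$. Eldan's stochastic localization
\cite{Eldan} does produce tilts with controlled covariance. However, they contain an additional
Gaussian factor, and their linear part does not have the distribution we need.
In Section \ref{sec_upper} we show that a Gaussian factor which is centered at the barycenter may
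be removed at a small cost. In Section \ref{sec_loc} we steer the localization so that the
remaining linear tilt is a prescribed martingale, and prove Theorem \ref{thm_laplace}.
In Section \ref{sec_density} we pass to densities. We rely on the recent proof of the
Kannan-Lov\'asz-Simonovits conjecture by Bizeul, Klartag and Lehec \cite{BKL}, which builds on a
criterion of Song and Zhang; see also \cite{BK}.

\medskip
The letters $c,C,C'$ stand for positive universal constants, not necessarily the same at each
occurrence. Constants with a subscript are fixed. We use $|\cdot|$ for the Euclidean norm of a
vector, matrix or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_{S_4}$ for the
Schatten $4$-norm. If $T$ is a symmetric tensor, then $T(v)$ and $T(B)$ are its contractions with
a vector $v$ and a matrix $B$, while $T\circ B$ is the linear map $v\mapsto T(Bv)$.
We write $h$ for differential entropy, $D(\cdot\|\cdot)$ for relative entropy, and $G$ for a
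standard Gaussian vector in $\RR^n$. We may assume that $n$ is large, since an isotropic,
log-concave density on the line lies between two positive universal constants on $[-c,c]$.

\section{An upper bound for the Laplace transform}\label{sec_upper}

We use the following facts about an isotropic, log-concave random vector $Y$ in $\RR^k$, whose
$m^{th}$ cumulant tensor is denoted by $\tilde\kappa_m$.
\begin{enumerate}
\item[(F1)] ${\rm Var} f(Y)\leq C\,\EE|\nabla f(Y)|^2$ for locally Lipschitz $f$
\cite[Theorem 1.1]{BKL}. By the usual concentration argument,
$\EE\exp(c\,||Y|-\sqrt k|)\leq C$.
\item[(F2)] $|\tilde\kappa_m(v)|\leq C|v|$ for $m=3,4$ and $v\in\RR^k$
\cite[Theorem 4.1]{BKL}. For $m=3$ see also \cite{Bizeul, CK, Letwin}. By duality,
$|\tilde\kappa_3(B)|\leq C|B|$ for any matrix $B$.
\item[(F3)] The density of $Y$ is at most $C^k$. This is the slicing theorem \cite{KL}.
\end{enumerate}
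Call a probability measure \emph{regular} if its density is $e^{-V}$ with $V$ smooth and
$\eps\,\id\leq\nabla^2V\leq\eps^{-1}\id$ for some $\eps>0$. In this section and the next, the law
$\mu$ of $X$ is assumed to be regular. None of the estimates depends on $\eps$.

For a probability measure $\nu$ with barycenter $b_\nu$, the Gibbs variational principle gives
\begin{equation}\label{eq_gibbs}
 \Lambda(z)\geq\langle z,b_\nu\rangle-D(\nu\|\mu).
\end{equation}
The next proposition exhibits measures for which this is almost an equality.

\begin{proposition}\label{prop_upper}
Let $0<\tau\leq c$, let $z,a\in\RR^n$, and let $Q$ be a matrix with $0\leq Q\leq4\tau\,\id$.
Suppose that the probability measure
\begin{equation}\label{eq_pi}
 d\pi(x)\propto\exp\left(\langle z,x\rangle-\tfrac12\langle Q(x-a),x-a\rangle\right)d\mu(x)
\end{equation}
has barycenter $a$, and that its covariance $A$ satisfies $\tr A^{100}\leq C_1n$. Set
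$R=\langle z,a\rangle-D(\pi\|\mu)$. Then, with $C$ depending only on $C_1$,
$$ \Lambda((1-\tau)z)\leq R+Cn\tau^2. $$
\end{proposition}

We need two lemmas. The first one starts from the transportation argument of Cordero-Erausquin
\cite{CE}. The role of the centering is reminiscent of the $H^{-1}$-inequality of Barthe and
Klartag \cite{BaK}.

\begin{lemma}\label{lem_transport}
In the setting of Proposition \ref{prop_upper}, any regular measure $\nu$ satisfies
$$ \langle z,b_\nu\rangle-D(\nu\|\mu)\leq R+Cn\tau^2+C\tau^4\sqrt{n\tr\Cov(\nu)}. $$
\end{lemma}

\begin{proof}
Put $J(\nu)=D(\nu\|\mu)-\langle z,b_\nu\rangle=\int U\,d\nu-h(\nu)$, where
$U(x)=V(x)-\langle z,x\rangle$ is convex. Thus $J(\pi)=-R$. We work in the coordinates $\xi$
given by $x=a+A^{1/2}\xi$. In these coordinates $\pi$ is isotropic, with density proportional to
$\exp(-U-\langle\Sigma\xi,\xi\rangle/2)$, where
$$ \Sigma=A^{1/2}QA^{1/2}\leq4\tau A. $$
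All expectations below are with respect to $\pi$. Let $\xi\mapsto\xi+w(\xi)$ be the Brenier map
from $\pi$ to $\nu$. It is bi-Lipschitz by Caffarelli's theorem \cite{Caf}, and $H=\nabla w$ is
symmetric with $H>-\id$. By the change of variables formula, the convexity of $U$ and
integration by parts,
\begin{equation}\label{eq_convexity}
\begin{split}
 J(\nu)-J(\pi)&\geq\EE\langle\nabla U,w\rangle-\EE\log\det(\id+H)\\
 &=\EE\left[\tr H-\log\det(\id+H)\right]-\EE\langle\Sigma\xi,w\rangle.
\end{split}
\end{equation}

Let $P_t=e^{tL}$ be the Langevin semigroup of $\pi$, acting coordinatewise. Set
$t_0=\tau^{-1/2}$ and $g=\int_0^{t_0}P_t\xi\,dt$, so that $-Lg=\xi-P_{t_0}\xi$.
As $\pi$ is log-concave, $P_t$ does not increase Lipschitz constants, and hence
$\|\nabla g\|\leq t_0$. By (F1) and the spectral theorem, for $v\in\RR^n$,
\begin{equation}\label{eq_spectral}
 \EE|\nabla\langle g,v\rangle|^2\leq C|v|^2
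 \qquad\text{and}\qquad
 \EE\langle P_{t_0}\xi,v\rangle^2\leq e^{-ct_0}|v|^2.
\end{equation}
Let $\Pi$ be the spectral projection of $\Sigma$ corresponding to $[0,1/(2t_0)]$. Then
$$
 \Sigma\xi=-L(\Sigma\Pi g)+\Sigma r,
 \qquad\text{where}\qquad r=\Pi P_{t_0}\xi+(\id-\Pi)\xi.
$$
Note that $\EE r=0$. If $S$ is the symmetric part of $\Sigma\Pi\nabla g$, then
\begin{equation}\label{eq_split}
 \EE\langle\Sigma\xi,w\rangle=\EE\langle S,H\rangle
 +\EE\left\langle QA^{1/2}r,\,A^{1/2}(w-\EE w)\right\rangle.
\end{equation}
We have $\|S\|\leq1/2$, and $\EE|S|^2\leq C\tr\Sigma^2\leq C'n\tau^2$ by (\ref{eq_spectral}).
The matrix $(\id-S)(\id+H)$ has positive eigenvalues. Applying $\log\lambda\leq\lambda-1$ to each
of them, we get
\begin{equation}\label{eq_young}
 \langle S,H\rangle-\tr H+\log\det(\id+H)\leq-\tr S-\log\det(\id-S)\leq|S|^2.
\end{equation}
It remains to bound the last term in (\ref{eq_split}). Since $Q\leq\id$, by (\ref{eq_spectral}),
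$$
 \EE|QA^{1/2}r|^2\leq\EE\langle\Sigma r,r\rangle
 \leq e^{-ct_0}\tr\Sigma+(2t_0)^{99}\tr\Sigma^{100}\leq Cn\tau^8.
$$
In the original coordinates, $A^{1/2}w$ is the difference of two random vectors with laws $\nu$
and $\pi$. Thus the $L^2$-norm of $A^{1/2}(w-\EE w)$ is at most
$\sqrt{\tr\Cov(\nu)}+\sqrt{\tr A}$. The lemma follows from (\ref{eq_convexity}),
(\ref{eq_split}), (\ref{eq_young}) and the Cauchy-Schwarz inequality.
\end{proof}

We have no useful bound for $\tr\Cov(\nu)$ when $\nu$ is a tilt of $\mu$. The following weaker
information will suffice.

\begin{lemma}\label{lem_det}
For any log-concave probability measure $\nu$ with a density, and any $\tau>0$,
$$ \log\det\left(\id+\tau^4\Cov(\nu)\right)\leq C\tau^2\left(n+D(\nu\|\mu)\right). $$
\end{lemma}

\begin{proof}
Write $D=D(\nu\|\mu)$, and let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of
$\Cov(\nu)$. Let $f$ and $g$ be the densities of the marginals of $\mu$ and $\nu$ on the span of
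the first $m$ eigenvectors. Let $x_0$ be the maximum point of $f$. Then
$f(x_0)\geq e^{-h(f)}\geq(2\pi e)^{-m/2}$. For $0<\beta<1$ we integrate the inequality
$f(x_0+\beta y)\geq f(x_0)^{1-\beta}f(x_0+y)^\beta$ and obtain $\int f^\beta\leq(C/\beta)^m$.
Relative entropy decreases under projections, so by Jensen's inequality,
$$
 h(g)\leq\beta\int g\log\frac1f+\log\int f^\beta\leq\beta\,(h(g)+D)+m\log\frac C\beta.
$$
With $\beta=m/(2m+D)$ this gives $h(g)\leq m\log(C'/\beta)$. On the other hand,
$h(g)\geq(m/2)\log\lambda_m-Cm$ by (F3). Hence $\lambda_m\leq C(n+D)^2/m^2$. We conclude by using
$\sum_{m\geq1}\log(1+x^2/m^2)\leq Cx$ for $x>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_upper}]
Let $\nu$ be the probability measure proportional to $e^{(1-\tau)\langle z,x\rangle}d\mu(x)$, and
let $X'$ have law $\nu$. Set $Y=X'+\tau^{-2}G$ with $G$ independent of $X'$. The conditional law
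$\nu_Y$ of $X'$ given $Y$ is regular, and $\Cov(\nu_Y)\leq\tau^{-4}\id$ by the Brascamp-Lieb
inequality. Furthermore,
$$
 \EE D(\nu_Y\|\mu)-D(\nu\|\mu)=h(Y)-h(\tau^{-2}G)\leq\tfrac12\log\det(\id+\tau^4\Cov(\nu)).
$$
Apply Lemma \ref{lem_transport} to $\nu_Y$, average over $Y$, and use Lemma \ref{lem_det}:
\begin{equation}\label{eq_absorb}
 \langle z,b_\nu\rangle-D(\nu\|\mu)\leq R+Cn\tau^2+C'\tau^2D(\nu\|\mu).
\end{equation}
Now $D(\nu\|\mu)=(1-\tau)\langle z,b_\nu\rangle-\Lambda((1-\tau)z)$ and $\Lambda\geq0$.
Therefore $\langle z,b_\nu\rangle\geq D(\nu\|\mu)$, and the left-hand side of (\ref{eq_absorb}) is
at least $\Lambda((1-\tau)z)+\tau D(\nu\|\mu)$. The proposition follows for $\tau\leq1/C'$.
\end{proof}

\section{Stochastic localization with a prescribed tilt}\label{sec_loc}

Write $K=\EE X^{\otimes3}$, and let
$$ q(z)=\frac{|z|^2}{2}+\frac{K(z,z,z)}{6} $$
be the cubic Taylor polynomial of $\Lambda$. We will compare $\Lambda$ with $q$ on a random
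two-dimensional subspace, parameterized by $\omega\in\RR^2$. Let $c_0$ be a small universal
constant. Put $s_0=c_0/\sqrt{\log n}$ for part (i) of Theorem \ref{thm_laplace} and $s_0=c_0$ for
part (ii). Define
$$ \tau(\omega)=|\omega|^2+n^{-3/5}. $$
Let $\cG$ be a maximal subset of $\{0<|\omega|\leq2s_0\}$ in which distinct points satisfy
$|\omega-\omega'|\geq\min\{\tau(\omega),\tau(\omega')\}$. Every $\omega$ in this disc is within
distance $\tau(\omega)$ of $\cG$. By comparing areas,
\begin{equation}\label{eq_count}
 \#\{\omega\in\cG\,;\,r\leq\tau(\omega)\leq2r\}\leq C/r,
 \qquad\text{and hence}\qquad\#\cG\leq Cn^{3/5}.
\end{equation}

For $y\in\RR^n$ and $Q\geq0$, consider the probability measure
$\pi=\mathcal Z^{-1}e^{\langle y,x\rangle-\langle Qx,x\rangle/2}\mu$. Let $a,A,\kappa_3,\kappa_4$
be its first four cumulants. This measure has the form (\ref{eq_pi}) with
$$ z=y-Qa. $$
The term $Qa$ is analogous to the Onsager correction in mean-field models. By the Brascamp-Lieb
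inequality $A\leq(Q+\eps\,\id)^{-1}$, so $\|Q^{1/2}A^{1/2}\|<1$ and $\id-QA$ is invertible.

Let $(\mathbf W_u)_{0\leq u\leq1}$ be an $n\times2$ matrix of independent standard Brownian
motions. Let $\Gamma_u$ be an adapted process of $n\times n$ matrices with
$0\leq\Gamma_u\leq\id$, to be chosen later, and set $M_u=\int_0^u\Gamma\,d\mathbf W$.
For each $\omega\in\cG$ we run a localization process. We suppress $\omega$ from the notation, and
write $s=|\omega|$, $\tau=\tau(\omega)$ and $W=\mathbf W\omega/s$. The process starts at $y=0$,
$Q=0$, and solves
\begin{equation}\label{eq_sde}
 dy=N\,dW+NN^Ta\,du,\qquad dQ=NN^Tdu,\qquad N=s(\id-QA)^{-1}\Gamma.
\end{equation}
This is Eldan's process \cite{Eldan} with control matrix $N$. By It\^o's formula,
$d\pi_u(x)=\langle x-a,N\,dW\rangle\pi_u(x)$. The logarithmic Laplace transform $\Lambda_u$ of
$\pi_u$ therefore satisfies
$$ d\Lambda_u(v)=\langle\nabla\Lambda_u(v)-a,N\,dW\rangle
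 -\tfrac12|N^T(\nabla\Lambda_u(v)-a)|^2du. $$
Differentiating at $v=0$, we obtain
\begin{equation}\label{eq_cumulants}
\begin{gathered}
 da=AN\,dW,\qquad dA=\kappa_3(N\,dW)-ANN^TA\,du,\\
 d\kappa_3=\kappa_4(N\,dW)-3\,{\rm Sym}\left(\kappa_3\circ NN^TA\right)du,
\end{gathered}
\end{equation}
where Sym is the symmetrization of a $3$-tensor. The point of our choice of $N$ is that
$$ dz=(\id-QA)N\,dW=s\,\Gamma\,dW,\qquad\text{that is,}\qquad z_u=M_u\omega. $$
Say that $\Gamma$ is \emph{admissible} if $\|A^{1/2}N\|\leq1/4$ for all $\omega\in\cG$ and at all
times. The next lemma is a variant of a standard computation, see e.g. \cite{Eldan, LV}.

\begin{lemma}\label{lem_trace}
Let $\Gamma$ be admissible and $\omega\in\cG$. Then $\|N\|\leq2s$ and $\|Q\|\leq4s^2$.
If $\|A^{1/2}N\|\leq\eta$ at all times, then for any integer $p\geq2$ and $0\leq u\leq1$,
\begin{equation}\label{eq_trace}
 \EE\tr A_u^p\leq n\,e^{Cp^2\eta^2}.
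\end{equation}
Moreover, $\sup_{u\leq1}\tr A_u^{100}\leq C_1n$ with probability at least $1-C/n$.
\end{lemma}

\begin{proof}
Since $N=s\Gamma+QAN$ and $\|Q^{1/2}A^{1/2}\|\leq1$, we have $\|N\|\leq s+\|Q\|^{1/2}/4$.
As long as $\|Q\|\leq4s^2$ this gives $\|N\|\leq3s/2$, so $\|Q\|$ cannot reach $4s^2$ by time one.

Let $Ae_i=\lambda_ie_i$ with $(e_i)$ orthonormal, and let $\tilde\kappa_m$ be the cumulants of
$A^{-1/2}(x-a)$ under $\pi$. By (\ref{eq_cumulants}) and (F2), the drift of $\tr A^p$ is at most
$$
 \frac{p^2}{2}\sum_{i,j}\max(\lambda_i,\lambda_j)^{p-2}\lambda_i\lambda_j\,
 \eta^2|\tilde\kappa_3(e_i,e_j)|^2\leq Cp^2\eta^2\tr A^p.
$$
This proves (\ref{eq_trace}). The martingale part is
$p\langle A^p,\tilde\kappa_3(A^{1/2}N\,dW)\rangle$, and its quadratic variation grows at rate at
most $Cp^2\tr A^{2p}$. Take $p=100$. By (\ref{eq_trace}) and Doob's inequality, this martingale
stays below $n$ with probability at least $1-C/n$. On this event we apply Gr\"onwall's lemma.
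\end{proof}

Recall that $R=\langle z,a\rangle-D(\pi\|\mu)$.

\begin{lemma}\label{lem_errors}
Let $\Gamma$ be admissible and $\omega\in\cG$. With probability at least $1-C/n-e^{-c/\tau}$, at
time one,
$$ |R-q(z)|\leq Cn\tau^2\qquad\text{and}\qquad|a-\nabla q(z)|\leq C\sqrt n\,\tau. $$
\end{lemma}

\begin{proof}
We have $R=\log\mathcal Z-\frac12\langle Qa,a\rangle+\frac12\tr(QA)$ and
$d\log\mathcal Z=\langle a,N\,dW\rangle+\frac12|N^Ta|^2du$. From (\ref{eq_cumulants}) and the
identity $N-QAN=s\Gamma$,
$$
 dR=\langle a,dz\rangle+\tfrac12\langle Q,\kappa_3(N\,dW)\rangle
 +\tfrac12\left[s^2\langle\Gamma^2,A\rangle-|A^{1/2}QAN|^2\right]du.
$$
Consider the four errors
$$ \Delta_3=\kappa_3-K,\qquad\Delta_2=A-\nabla^2q(z),\qquad\Delta_1=a-\nabla q(z),
 \qquad\Delta_0=R-q(z). $$
They vanish at time zero, and
\begin{align*}
 d\Delta_3&=\kappa_4(N\,dW)-3\,{\rm Sym}(\kappa_3\circ NN^TA)\,du,\\
 d\Delta_2&=\Delta_3(dz)+\kappa_3(QAN\,dW)-ANN^TA\,du,\\
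 d\Delta_1&=\Delta_2\,dz+AQAN\,dW-\tfrac12s^2K(\Gamma^2)\,du,\\
 d\Delta_0&=\langle\Delta_1,dz\rangle+\tfrac12\langle Q,\kappa_3(N\,dW)\rangle
 +\tfrac12\left[s^2\langle\Gamma^2,\Delta_2\rangle-|A^{1/2}QAN|^2\right]du.
\end{align*}
We need two general estimates. First, for $m=3,4$, any vector $v$ and any matrix $B$,
\begin{equation}\label{eq_tensor}
 |\kappa_m(v)|\leq C\|A\|^{m/2}|v|,\qquad
 |\kappa_m\circ B|^2\leq C\sqrt{\tr A^{2m-2}}\;\|A^{1/2}B\|_{S_4}^2.
\end{equation}
The first inequality is immediate from (F2). For the second, let $b_l$ and $v_l$ be the singular
values and left singular vectors of $A^{1/2}B$. By the arithmetic-geometric mean inequality and
the symmetry of $\tilde\kappa_m$,
$$ |\kappa_m\circ B|^2\leq\sum_{l,j}b_l^2\,\lambda_j^{m-1}\,|\tilde\kappa_m(v_l,e_j)|^2. $$
By (F2), all row and column sums of the matrix $(|\tilde\kappa_m(v_l,e_j)|^2)_{l,j}$ are at most
$C$. The Cauchy-Schwarz inequality now yields (\ref{eq_tensor}).

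Second, let $Y_u=\int_0^uH\,dW$ take values in a Euclidean space, with $|H|^2\leq\alpha$ and
$\|H\|^2\leq\beta$. Then
\begin{equation}\label{eq_mart}
 \PP\left(\sup_{u\leq1}|Y_u|^2\geq2\alpha\right)\leq e^{-\alpha/(16\beta)}.
\end{equation}
Indeed, when $|Y|^2$ first reaches $2\alpha$, the martingale $|Y_u|^2-\int_0^u|H|^2$ is at least
$\alpha$, while its quadratic variation is at most $8\alpha\beta$.

By Lemma \ref{lem_trace} we may stop the process when $\tr A^{100}$ exceeds $C_1n$. Before this
time $\|A\|\leq Cn^{1/100}$, $\|N\|\leq2\sqrt\tau$ and $\|Q\|\leq4\tau$. Write
$d\Delta_j=H_j\,dW+f_j\,du$. We treat $j=3,2,1,0$ in this order, stopping also when a bound
obtained at an earlier step fails. By (\ref{eq_tensor}), (F2) and H\"older's inequality for
Schatten norms, the first three columns below are upper bounds, up to universal factors:
$$
\begin{array}{c|c|c|c|c}
 j&|H_j|^2&\|H_j\|^2&|f_j|&\alpha_j\\ \hline
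 3&n\tau&n^{1/20}\tau&\sqrt n\,\tau&n\tau\\
 2&n\tau^2&n^{1/20}\tau&\sqrt n\,\tau&n\tau^2\\
 1&n\tau^3&n\tau^3&\sqrt n\,\tau&n\tau^2\\
 0&n^{21/20}\tau^3&n^{21/20}\tau^3&n\tau^2&n^2\tau^4
\end{array}
$$
Here row $j$ uses the bounds $|\Delta_i|^2\leq C\alpha_i$ for $i>j$. For $\|H_2\|$ we used
$|\Delta_3(v)|\leq|\kappa_3(v)|+|K(v)|$, and in the last two rows we used
$|\Gamma^2|\leq\sqrt n$ and $|Q|\leq4\sqrt n\,\tau$. In each row, (\ref{eq_mart}) with
$\alpha=C\alpha_j$ gives $\sup_u|\Delta_j|^2\leq C'\alpha_j$. Since $\tau\geq n^{-3/5}$, the
probability of failure is at most $\exp(-cn^{7/20})$ for $j=3,2,0$. For $j=1$ it is at most
$e^{-c/\tau}$.
\end{proof}

\begin{corollary}\label{cor_plane}
Let $\Gamma$ be admissible. With probability at least $0.99$ the following holds.
We have $\tr A_u^{100}\leq C_1n$ for all $\omega\in\cG$ and $u\leq1$. If
$\int_0^1\tr\Gamma^2du\geq n/2$, then the range $E$ of $M_1$ is two-dimensional, and
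\begin{equation}\label{eq_plane}
 |\Lambda(x)-q(x)|\leq C\left(\frac{|x|^4}{n}+n^{-1/5}\right)
 \qquad\text{for all }x\in E\text{ with }|x|\leq s_0\sqrt n/2.
\end{equation}
\end{corollary}

\begin{proof}
By (\ref{eq_count}), the sum of $C/n+e^{-c/\tau(\omega)}$ over $\cG$ is arbitrarily small when
$c_0$ is small and $n$ is large. We may thus assume that the conclusions of Lemmas
\ref{lem_trace} and \ref{lem_errors} hold for all $\omega\in\cG$.

Write $M=M_1$. By It\^o's formula, the entries of $M^TM-(\int_0^1\tr\Gamma^2du)\,\id$ have second
moments at most $Cn$. We may therefore assume that both singular values of $M$ lie in
$[\sqrt n/2,2\sqrt n]$. For a unit vector $e\in\RR^2$, the process $v=M_ue$ satisfies
$\EE|v|^4\leq Cn^2$ and
$$ dK(v,v,v)=3K(v,v,dv)+3\langle\Gamma^2,K(v)\rangle\,du. $$
By (F2) it follows that $\EE|K(Me,Me,Me)|\leq Cn$. A cubic form on $\RR^2$ is determined by its
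values in four directions. Hence, outside an event of small probability,
$|K(x,x,x)|\leq C|x|^3/\sqrt n$ on $E$. Consequently, the restriction of $q$ to
$\{x\in E\,;\,|x|\leq\sqrt n\}$ has Hessian bounded by $C$.

Let $x=M\omega$ with $|x|\leq s_0\sqrt n/2$, and put $\tau=\tau(\omega)$. Then
$|\omega|\leq s_0$, and it suffices to prove that $|\Lambda(x)-q(x)|\leq Cn\tau^2$.
Approximate by points $\omega_1,\omega_2,\omega_3\in\cG$ the vertices of an equilateral triangle
with center $\omega$ and radius $100\tau$. As $c_0$ is small, $\tau_i=\tau(\omega_i)\leq2\tau$,
and $\omega$ lies in the convex hull of the points $(1-\tau_i)\omega_i$. Let $z_i=M\omega_i$,
$a_i$ and $R_i$ be the corresponding values at time one, and set $x_i=(1-\tau_i)z_i$.
All points $z_i,x_i$ are within $C\sqrt n\,\tau$ of $x$, and $|z_i|^2\leq Cn\tau$.
By Proposition \ref{prop_upper} and Lemma \ref{lem_errors},
$$ \Lambda(x_i)\leq q(z_i)+Cn\tau^2\leq q(x_i)+C'n\tau^2. $$
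The convexity of $\Lambda$ and the bound on the Hessian of $q$ give
$\Lambda(x)\leq q(x)+Cn\tau^2$. In the other direction, by (\ref{eq_gibbs}) and
Lemma \ref{lem_errors},
$$
 \Lambda(x)\geq R_1+\langle x-z_1,a_1\rangle
 \geq q(z_1)+\langle x-z_1,\nabla q(z_1)\rangle-Cn\tau^2\geq q(x)-C'n\tau^2.
$$
\end{proof}

It remains to choose $\Gamma$. For part (i) we take $\Gamma=\id$ for as long as possible. For
part (ii) we slow down the martingale in every direction that is dangerous for one of the
processes. This idea comes from the random walks used in discrepancy theory \cite{Bansal, LoM}.

\begin{proof}[Proof of Theorem \ref{thm_laplace}]
(i) Let $\Gamma=\id$ until the first time that $\|A\|=2$ for some $\omega\in\cG$, and let
$\Gamma=0$ afterwards. While $\|Q\|\leq4s^2$ we have $\|QA\|\leq1/4$ and $\|N\|\leq4s/3$.
Hence these bounds persist up to time one, and $\Gamma$ is admissible with
$\|A^{1/2}N\|\leq2s$. Apply (\ref{eq_trace}) with $p=\lceil4\log n\rceil$. For each $\omega$,
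$$ \PP(\|A_1\|\geq2)\leq2^{-p}\,n\,e^{Cp^2s_0^2}\leq1/n, $$
provided that $c_0$ is small. By (\ref{eq_count}), with probability $1-o(1)$ we never stop, and
then $M_1=\mathbf W_1$. Let $G$ be the first column of $\mathbf W_1$, so that $\theta=G/|G|$ is
uniform on the sphere. By (F2),
$$ \EE K(G,G,G)^2=6|K|^2+9|K(\id)|^2\leq Cn. $$
Thus, with probability at least $0.999$,
\begin{equation}\label{eq_third}
 |K(\theta,\theta,\theta)|\leq C/n.
\end{equation}
Now (\ref{eq_laplace}) follows from (\ref{eq_plane}) and (\ref{eq_third}).

\medskip
(ii) For $\omega\in\cG$ write $\Sigma=A^{1/2}QA^{1/2}$ as before, and define
$$
 B_\omega=16s^2A^{1/2}(\id-\Sigma)^{-2}A^{1/2},\qquad
 \Gamma=\Big(\id+\sum_{\omega\in\cG}B_\omega^2\Big)^{-1/4}.
$$
The equations (\ref{eq_sde}) for $\omega\in\cG$ then form a single system with smooth
coefficients. The square root is operator monotone, so $\Gamma^{-2}\geq B_\omega$. Since
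$A^{1/2}N=s(\id-\Sigma)^{-1}A^{1/2}\Gamma$, we get $16N^TAN=\Gamma B_\omega\Gamma\leq\id$.
Thus $\Gamma$ is admissible. The solution does not explode, because $N$ and $Q$ stay bounded and
$a$ grows at most linearly in $y$.

We check that $\tr\Gamma^2\geq n/2$ on the event of Corollary \ref{cor_plane}. The number of
eigenvalues of $\Sigma$ above $1/2$ is at most $4\tr\Sigma^2\leq Cns^4$. Therefore $B_\omega$ is
at most $64s^2A$ plus a positive semi-definite matrix of rank at most $Cns^4$. For the concave
function $f(x)=x/(1+x)$, the min-max principle gives $\tr f(B_\omega^2)\leq Cns^4$.
Rotfel'd's inequality states that $\tr f(\cdot)$ is subadditive on positive semi-definite
matrices. Together with (\ref{eq_count}) it yields
$$
 n-\tr\Gamma^2\leq\tr(\id-\Gamma^4)=\tr f\Big(\sum_{\omega}B_\omega^2\Big)
 \leq Cn\sum_\omega\tau(\omega)^2\leq C'c_0^2\,n\leq\frac n2.
$$
So there is a plane $E$ that satisfies (\ref{eq_plane}) with $s_0=c_0$. The odd function
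$K(\theta,\theta,\theta)$ vanishes at some point $\theta$ of the unit circle of $E$. This is the
desired direction.

\medskip
Finally we remove the regularity assumption. An isotropic, log-concave $\mu$ is a weak limit of
regular, isotropic measures $\mu_j$, see \cite[Section 2]{BKL}. Suppose that (\ref{eq_laplace})
holds for $\mu_j$ and $\theta_j$ on $[-T,T]$, and that $\theta_j\to\theta$. By uniform
integrability it holds for $\mu$ and $\theta$ on $(-T,T)$. This settles (ii). For (i), use the
directions that are good for infinitely many $j$; they form a set of measure at least $0.98$.
\end{proof}

\section{From the Laplace transform to the density}\label{sec_density}

When an error of order one is allowed, the log-concavity of $p_\theta$ does the work.

\begin{lemma}\label{lem_real}
Let $\theta\in S^{n-1}$, $t\in\RR$ and $\delta\geq1$. Assume that
$|\Lambda(s\theta)-s^2/2|\leq\delta$ whenever $|s-t|\leq7\sqrt\delta$. Then
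$|\log(p_\theta(t)/\varphi(t))|\leq C\delta$.
\end{lemma}

\begin{proof}
The log-concave function $g(x)=p_\theta(t+x)e^{tx+t^2/2}$ satisfies
$g(0)/\varphi(0)=p_\theta(t)/\varphi(t)$ and
\begin{equation}\label{eq_g}
 \log\int_\RR e^{\lambda x}g(x)\,dx-\frac{\lambda^2}{2}
 =\Lambda((t+\lambda)\theta)-\frac{(t+\lambda)^2}{2}.
\end{equation}
Put $r=\sqrt\delta$. Using (\ref{eq_g}) with $\lambda=4r$, $r$ and $7r$ respectively,
$$
 \int_\RR e^{4rx}g\geq e^{7\delta},\qquad
 \int_{-\infty}^re^{4rx}g\leq e^{9\delta/2},\qquad
 \int_{7r}^\infty e^{4rx}g\leq e^{9\delta/2}.
$$
Hence $g\geq e^{-C\delta}$ at some point of $[r,7r]$, and likewise at some point of $[-7r,-r]$.
By log-concavity, $g\geq e^{-C\delta}$ on $[-1,1]$. If $g(0)\geq1$, then log-concavity also gives
$g\geq e^{-C\delta}\sqrt{g(0)}$ on $[0,1/2]$. Since $\int g\leq e^\delta$, we get
$g(0)\leq e^{C'\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_exist}]
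Take $\theta$ from Theorem \ref{thm_laplace}(ii), and let $\delta=C_2(1+t^4/n)$ with $C_2$ large.
If $|t|\leq c\sqrt n$ with $c$ small, then $|s-t|\leq7\sqrt\delta$ implies
$|s|\leq2|t|+7\sqrt{C_2}$. Thus Lemma \ref{lem_real} applies and gives (\ref{eq_exist}).
Consider now any sequence of random vectors and points $t$ along which $(1+t^4)/n\to0$.
By (\ref{eq_laplace}), the right-hand side of (\ref{eq_g}) tends to zero for every fixed
$\lambda$, and so $g\to\varphi$ weakly. For log-concave functions, weak convergence to $\varphi$
implies pointwise convergence. In particular $g(0)\to\varphi(0)$.
\end{proof}

In order to reach the accuracy $1/n$ we move to the complex plane. There, a bound of order one
on a disc of radius $cn^{1/4}$ improves itself through Cauchy's estimates. Write
$$ \ell_\theta(\zeta)=\EE e^{\zeta\langle X,\theta\rangle},\qquad
 r_\theta(\zeta)=e^{-\zeta^2/2}\ell_\theta(\zeta),\qquad\rho=c_1n^{1/4}, $$
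where $c_1$ is a sufficiently small universal constant.

\begin{lemma}\label{lem_complex}
On a set of directions of measure at least $0.95$, the conclusion of
Theorem \ref{thm_laplace}(i) holds, and in addition,
$$
 \sup_{|\zeta|\leq2\rho}|r_\theta(\zeta)|\leq C\qquad\text{and}\qquad
 \int_{|\xi|\geq\rho}|\ell_\theta(i\xi)|\,d\xi\leq Cne^{-\rho^2/64}.
$$
\end{lemma}

\begin{proof}
Let $\theta=G/|G|$. With probability $1-o(1)$ we have $\sqrt n/2\leq|G|\leq2\sqrt n$.
Let $X'$ be an independent copy of $X$. The vectors $Y_\pm=(X\pm X')/\sqrt2$ are isotropic and
log-concave. For $w\in\CC$ define
$$ \Psi(w)=\EE_X\left[e^{w\langle X,G\rangle-w^2|G|^2/2}\,1_{\{|X|\leq2\sqrt n\}}\right]. $$
Let $|w|\leq8\rho/\sqrt n$ and $\alpha={\rm Re}\,w^2$. By Gaussian integration,
$$
 \EE_G|\Psi(w)|^2=(1+2\alpha)^{-n/2}\,\EE\left[
 \exp\left(\frac{w^2|X|^2+\bar w^2|X'|^2+2|w|^2\langle X,X'\rangle}{2(1+2\alpha)}\right)
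 1_{\{|X|,|X'|\leq2\sqrt n\}}\right].
$$
Note that $2\langle X,X'\rangle=2|Y_+|^2-|X|^2-|X'|^2$. Hence the numerator in the exponent
differs from $2\alpha n$ by at most
$$ Cc_1^2\left(\big||X|-\sqrt n\big|+\big||X'|-\sqrt n\big|+\big||Y_+|-\sqrt n\big|\right). $$
Also $(1+2\alpha)^{-n/2}e^{\alpha n/(1+2\alpha)}\leq1$. By (F1) and H\"older's inequality,
$\EE_G|\Psi(w)|^2\leq C$. By Cauchy's formula and Markov's inequality, with probability at least
$0.99$ we have $|\Psi|\leq C$ on the disc $|w|\leq4\rho/\sqrt n$. For $|\zeta|\leq2\rho$ and for
$\theta$ as in Theorem \ref{thm_laplace}(i), the truncation is harmless:
$$
 |r_\theta(\zeta)-\Psi(\zeta/|G|)|
 \leq e^{2\rho^2}\sqrt{\PP(|X|>2\sqrt n)\cdot\ell_\theta(2\,{\rm Re}\,\zeta)}
 \leq Ce^{6\rho^2-c\sqrt n}\leq C.
$$
This proves the first bound. For the second, observe that for real $\xi$,
$$ \EE_G\left|\ell_\theta(i\xi|G|/\sqrt n)\right|^2=\EE e^{-\xi^2|Y_-|^2/n}. $$
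When $|\xi|\geq\rho/2$, this is at most $e^{-\rho^2/16}+\PP(|Y_-|\leq\sqrt n/2)\leq Ce^{-\rho^2/16}$.
It is also at most $C(n/\xi^2)^4$, since an $8$-dimensional marginal of $Y_-$ has density at most
$C$. Taking the geometric mean of these bounds,
$$ \EE_G\left|\ell_\theta(i\xi|G|/\sqrt n)\right|\leq Ce^{-\rho^2/64}\,n/\xi^2. $$
Integrate over $|\xi|\geq\rho/2$, apply Markov's inequality, and change variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\Theta$ consist of the directions from Lemma \ref{lem_complex} that satisfy
(\ref{eq_third}). The proof of (\ref{eq_third}) did not use regularity, so
$\sigma_{n-1}(\Theta)\geq9/10$. Fix $\theta\in\Theta$. The function $r_\theta$ is holomorphic and
bounded by $C$ on the disc of radius $2\rho$. Since $X$ is isotropic, Cauchy's estimates and
(\ref{eq_third}) show that for $|\zeta|\leq3\rho/2$,
\begin{equation}\label{eq_schwarz}
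 r_\theta(\zeta)=1+\frac{K(\theta,\theta,\theta)}{6}\,\zeta^3+O\left(\frac{|\zeta|^4}{\rho^4}\right)
 =1+O\left(\frac{1+|\zeta|^4}{n}\right).
\end{equation}
By Fourier inversion and Lemma \ref{lem_complex},
$$
 p_\theta(t)=\frac1{2\pi i}\int_{-i\rho}^{i\rho}r_\theta(\zeta)e^{\zeta^2/2-t\zeta}\,d\zeta
 +O(ne^{-\rho^2/64}).
$$
For $|t|\leq\rho/8$ we shift the contour to the line ${\rm Re}\,\zeta=t$. The horizontal
segments contribute $O(\rho e^{-\rho^2/2})$, while $\varphi(t)\geq ce^{-\rho^2/128}$.
Hence, by (\ref{eq_schwarz}),
$$
 \frac{p_\theta(t)}{\varphi(t)}=\int_{-\rho}^\rho r_\theta(t+i\xi)\varphi(\xi)\,d\xi
 +O(ne^{-\rho^2/128})=1+O\left(\frac{1+t^4}{n}\right).
$$
This proves (\ref{eq_main}) for $|t|\leq c_2n^{1/4}$, with $c_2$ small. In the remaining range
we use Theorem \ref{thm_laplace}(i) and Lemma \ref{lem_real}, exactly as in the proof of
Theorem \ref{thm_exist}. They give the bound $C(1+t^4/n)\leq C't^4/n$.
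\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Let $T=c\sqrt{n/\log n}$. By (\ref{eq_main}) at the points $0,\pm T$ and log-concavity,
$p_\theta(x)\leq Ce^{-T|x|/5}$ for $|x|\geq T$. The ratio of the two tails, and the ratio of the
two $p^{th}$ moments, are averages of $p_\theta/\varphi$ with respect to a probability measure
$\eta$. This measure is proportional to $1_{\{x\geq t\}}\varphi(x)$ in the first case and to
$|x|^p\varphi(x)$ in the second. If $t\leq T/2$ and $p\leq c'T^2$, then the region $|x|>T$ has
$\eta$-measure at most $C/n$, and it contributes at most $C/n$ to the average.

Put $m=t$ or $m=2\sqrt p$, respectively. Then $v=(|x|-m)_+$ has uniformly subgaussian tails under
$\eta$. On $[-T,T]$ we have $x^4\leq8m^4+8v^4$ and $v^4/n\leq c^2v^2$. For small $c$ it follows
that
$$ \int_{-T}^Te^{C(1+x^4)/n}\,d\eta(x)\leq e^{C'(1+m^4)/n}. $$
Jensen's inequality gives the matching lower bound for the integral of $e^{-C(1+x^4)/n}$.
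Both estimates for $\theta\in\Theta$ follow.

For the direction in Theorem \ref{thm_exist}, the same argument with $T=c\sqrt n$ gives
$$ \|\langle X,\theta\rangle\|_p=\|Z\|_p\cdot\exp\left(O(1/p+p/n)\right)\qquad(1\leq p\leq c'n). $$
This covers the case where $p\to\infty$ and $p=o(n)$. For bounded $p$, the moments converge
because the Laplace transforms converge, by (\ref{eq_laplace}).
\end{proof}

\end{document}
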